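\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cat}[1]{\mathsf{#1}}
\newcommand{\Mot}{\cat{Mot}}
\newcommand{\Bord}{\cat{Bord}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\BSO}{B\mathrm{SO}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\lra}{\longrightarrow}

\title{Motivic TQFTs detect the Milnor sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gripaios and Randal-Williams have shown that topological quantum field theories (TQFTs) valued in vector spaces, or in any of a large class of similar categories, are blind to the Milnor sphere, and have asked what target would do better. We show that real algebraic varieties, with motivic integral kernels as morphisms, form such a target. By taking the path integral of abelian Chern--Simons theory in this category, we realise every character of the group of homotopy $(4k-1)$-spheres by an oriented TQFT. If tangential structures are allowed, then motivic TQFTs distinguish all closed simply-connected manifolds of dimension $d \geq 5$ with $d \not\equiv 1 \bmod 4$. We also construct finite-dimensional TQFTs, one dimension higher, whose state spaces detect every exotic $(4k-1)$-sphere.
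\end{abstract}

\maketitle

Could exotic spheres have been discovered using a topological quantum field theory (TQFT)? More broadly, is there a linear category, defined without reference to bordisms, in which TQFTs become complete invariants of smooth manifolds, at least in the range where surgery theory classifies them?

The known results are mostly negative. Semisimple TQFTs of even dimension see only the stable diffeomorphism class of a manifold \cite{Reutter, RSP}. They can detect Hitchin spheres \cite{RSP}, but Novey \cite{Novey} has shown that TQFTs satisfying a stronger form of semisimplicity do not determine even the homotopy type of a simply-connected manifold, in any dimension $\geq 6$. The most robust obstruction is that of Gripaios and Randal-Williams \cite{GRW}: no TQFT notices connected-sum with a homotopy sphere which bounds a parallelisable $4k$-manifold. This holds for every tangential structure and for every \emph{well-rounded} target, meaning one whose dualisable objects have locally residually finite automorphism groups. It rests, by way of \cite{KRW, KKM}, on Deligne's theorem \cite{Deligne} that a certain central extension of $\mathrm{Sp}_{2g}(\bZ)$ is not residually finite. The usual categories of modules and of quasicoherent sheaves are well-rounded, and the authors of \cite{GRW} ask what kind of target, other than a tautological one, would allow one to recover Milnor's theorem \cite{Milnor}.

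We answer this question using a target built from the Grothendieck ring of real algebraic varieties. We show that TQFTs of this kind: (i) distinguish all homotopy $(4k-1)$-spheres, using no structure beyond an orientation; (ii) distinguish all closed simply-connected manifolds of dimension $d \geq 5$ with $d \not\equiv 1 \bmod 4$, when tangential structures are allowed; (iii) similarly determine any closed oriented manifold of dimension $\geq 5$ with finite fundamental group, up to $h$-cobordism and finite ambiguity. By a separate argument we show that (iv) even TQFTs valued in finite-dimensional vector spaces can detect the Milnor sphere, if it plays the role of space rather than of spacetime. We make no claim about exotic 4-manifolds.

The idea is as follows. Milnor's invariant is the signature of a bounding manifold, and by a theorem of Wall \cite{WallNA} its behaviour under cutting and pasting is governed by the Maslov index. Abelian Chern--Simons theory turns Maslov indices into Gaussian integrals. The usual Gaussian integral only knows the signature of a quadratic form modulo 8, and this is of no use because the Milnor sphere bounds a manifold of signature 8. But if the integral is left unevaluated, as a class in a Grothendieck ring, then it remembers the signature itself.

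Let us describe the target. A \emph{variety} will be a reduced separated scheme of finite type over $\bR$. For a variety $S$, let $K(S)$ be the abelian group generated by isomorphism classes $[T,f]$ of varieties $T$ over $S$ equipped with a regular function $f$, subject to the relations
$$[T,f] = [Z,f] + [T \setminus Z, f] \qquad \text{and} \qquad [T \times \bA^1, f+t] = 0,$$
where $Z \subset T$ is closed and $t$ is the coordinate on $\bA^1$. This is the Grothendieck group of varieties with exponentials \cite{CL, HK}, and $[T,f]$ stands for the function on $S$ obtained by integrating $e^{if}$ along the fibres of $T$. The group $K := K(\mathrm{pt})$ is a commutative ring, with $[T,f][T',f'] = [T \times T', f+f']$, and each $K(S)$ is a $K$-module.

For a commutative $K$-algebra $R$ there is an $R$-linear category whose objects are varieties and whose morphisms from $U$ to $V$ are the elements of $K(U \times V) \otimes_K R$. These are composed as integral kernels:
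$$[T',f'] \circ [T,f] = [T \times_V T', f+f'].$$
Disjoint union is a direct sum, cartesian product is a symmetric monoidal structure, and the diagonal makes each object self-dual. We write $\Mot_R$ for the category of $\bZ/2$-graded objects, with the Koszul sign rule, in the idempotent completion of this category. A TQFT is \emph{motivic} if its target is some $\Mot_R$.

The rings we need are obtained by assigning numerical values to the two Gaussian integrals $\gamma_\pm := [\bA^1, \pm x^2]$. For $\zeta \in \bC^\times$ we set
$$K_\zeta := (K \otimes \bC)/(\gamma_+ - \zeta^2,\ \gamma_- - 1), \qquad \Mot_\zeta := \Mot_{K_\zeta}.$$
The crucial fact, proved in the Appendix, is that $K_\zeta$ is nonzero for \emph{every} $\zeta$. Thus it contains $\bC$ as a subring.

Our first result should be compared with \cite[Theorem 1]{GRW}. As usual, $\Theta_d$ denotes the group of oriented homotopy $d$-spheres.

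\begin{theorem}\label{thm:spheres}
Let $k \geq 2$ and let $\chi : \Theta_{4k-1} \to \bC^\times$ be any homomorphism. There is a $\zeta \in \bC^\times$ and an oriented TQFT $F : \Bord^{SO}_{4k-1} \to \Mot_\zeta$, taking values in $\bC$ on closed manifolds, such that $F(S^{4k-1}) \neq 0$ and
$$F(M \# \Sigma) = \chi(\Sigma) \cdot F(M) : F(P) \lra F(Q)$$
for every nonempty bordism $M : P \leadsto Q$ and every $\Sigma \in \Theta_{4k-1}$.
\end{theorem}

In particular a single TQFT distinguishes all 28 oriented homotopy 7-spheres.

We need some terminology for the proof. Manifolds are smooth, compact and oriented, and $\sigma$ denotes the signature. A tangential structure is a fibration $\theta : B \to \BSO$, and a $\theta$-structure on a manifold is a lift of its stable tangent bundle. Consider pairs $(M,m)$ of a closed $(4k-1)$-dimensional $\theta$-manifold and an integer, and identify $(M,m)$ with $(M', m - \sigma(W))$ whenever $W$ is a $\theta$-bordism from $M$ to $M'$. By Novikov additivity this is an equivalence relation, and the equivalence classes form an abelian group $\widetilde{\Omega}^\theta$, which is an extension of the bordism group $\Omega^\theta_{4k-1}$ by a cyclic group. We call a homomorphism $\widetilde{\Omega}^\theta \to \bC^\times$ a \emph{defect}. It amounts to a pair $(\omega,\zeta)$, where $\zeta \in \bC^\times$ and $\omega$ is a $\bC^\times$-valued invariant of closed $\theta$-manifolds satisfying
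$$\omega(M \sqcup M') = \omega(M)\,\omega(M') \qquad \text{and} \qquad \omega(\partial W) = \zeta^{\sigma(W)}.$$

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
We will use the following two statements.
\begin{enumerate}[(a)]
\item For each defect $(\omega, \zeta)$ there is a TQFT $F' : \Bord^\theta_{4k-1} \to \Mot_\zeta$, taking values in $\bC$ on closed manifolds, such that $F'(\Sigma) = \zeta^{-1}\omega(\Sigma)$ and $F'(M \# \Sigma) = \omega(\Sigma) F'(M)$ for each homotopy sphere $\Sigma$ with $\theta$-structure.

\item There is an integer $r \geq 2$ such that no exotic $(4k-1)$-sphere bounds a manifold of signature zero whose stable oriented tangent bundle is divisible by $r$.
\end{enumerate}
The first is proved in the next section. We deduce the theorem from them, and then prove the second.

Let $\theta_r : \BSO \to \BSO$ be multiplication by $r$ with respect to Whitney sum. Its homotopy fibre is connected and has finite homotopy groups. Let $\theta$ be the Moore--Postnikov stage of $\theta_r$ obtained by killing those of degree $>4k$, so that a $\theta$-structure on a $4k$-manifold lifts to a $\theta_r$-structure. Homotopy spheres with $\theta$-structure form a group under connected-sum, which maps to both $\widetilde{\Omega}^\theta$ and $\Theta_{4k-1}$. By (b) the kernel of the first map is contained in that of the second. As $\bC^\times$ is divisible, there is therefore a defect $(\omega,\zeta)$ such that $\omega(\Sigma, \ell) = \chi(\Sigma)$ for every $\theta$-structure $\ell$ on every homotopy sphere $\Sigma$. Let $F'$ be the TQFT given by (a).

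The space $\Str(M)$ of $\theta$-structures on a compact manifold has finitely many components, each having finitely many nonzero homotopy groups, all of them finite. We may therefore apply the finite path integral \cite[Sections 2 and 4]{RSP} to $F'$. This produces an oriented TQFT $F$ in which $F(P)$ is the colimit of the $F'(P,\ell)$ over $\ell \in \Str(P)$. The restriction of $F(M)$ to $F'(P,\ell)$ is the sum of the maps $F'(M,\ell_M)$ over the components of the space of extensions $\ell_M$ of $\ell$, a component being weighted by $\prod_{i \geq 1} |\pi_i|^{(-1)^i}$. (The colimits involved are finite sums of coinvariants of finite groups, so they exist in $\Mot_\zeta$.)

In particular $F(S^{4k-1})$ is a positive rational multiple of $\zeta^{-1}$. A homotopy sphere $\Sigma$ admits a stable framing \cite[Theorem 3.1]{KM}, and this covers the homotopy equivalence $M \# \Sigma \to M$ by a map of stable tangent bundles. We obtain an equivalence $\Str(M) \simeq \Str(M \# \Sigma)$ over $\Str(\partial M)$, under which corresponding structures differ by connected-sum with a $\theta$-structure on $\Sigma$. By (a), each term of $F(M \# \Sigma)$ is then $\chi(\Sigma)$ times the corresponding term of $F(M)$, as required.

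To prove (b), we claim that if $r$ is sufficiently divisible then
\begin{enumerate}[(1)]
\item every closed $4k$-dimensional $\theta_r$-manifold has signature divisible by $8|\mathrm{bP}_{4k}|$, and
\item the map $\pi^s_{4k-1} \to \Omega^{\theta_r}_{4k-1}$ from framed bordism is injective.
\end{enumerate}
Modulo torsion, the total Pontryagin class of $r\xi$ is $p(\xi)^r$. So the Pontryagin numbers in (1) are integer combinations of $\binom{r}{1}, \ldots, \binom{r}{k}$, and (1) follows from the signature theorem.

For (2), let $C_r$ be the cofibre of the map from the sphere spectrum to the Thom spectrum representing $\theta_r$-bordism, and let $m = |\pi^s_{4k-1}|$. The $C_r$ form an inverse system, ordered by divisibility. The kernel in (2) is the image of the composition
$$\pi_{4k}(C_r)/m \lra \pi_{4k}(C_1)/m \overset{\partial}\lra \pi^s_{4k-1}.$$
In a connected Hopf algebra over $\bF_p$, the $p^j$-th convolution power of the identity vanishes in degrees strictly between $0$ and $p^j$. Applying this to $H_*(\BSO;\bF_p)$ and using the Thom isomorphism, we find that the system $\{H_i(C_r;\bF_p)\}_r$ is pro-zero for all $i$ and $p$. By the Atiyah--Hirzebruch spectral sequence so is $\{\pi_{4k}(C_r;\bZ/m)\}_r$, and hence so is its subsystem $\{\pi_{4k}(C_r)/m\}_r$. This gives (2).

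Now suppose that $\Sigma$ bounds a $\theta_r$-manifold $W$ of signature zero. The induced structure on $\Sigma$ comes from a stable framing, because $\pi_{4k-1}(\BSO)=0$. By (2) this framing extends over some manifold $W'$ with boundary $\Sigma$, and by (1) applied to $W' \cup_\Sigma \overline{W}$ the signature of $W'$ is divisible by $8|\mathrm{bP}_{4k}|$. Thus $\Sigma$ is standard \cite[Section 7]{KM}, giving (b).
\end{proof}

To recover Milnor's theorem one does not need (b). Let $\theta$ be the homotopy fibre of $p_1 : \BSO \to K(\bZ/7,4)$. The formula $45\sigma = 7p_2 - p_1^2$ shows that closed 8-dimensional $\theta$-manifolds have signature divisible by 7, so there is a defect with $\zeta = e^{2\pi i/7}$. A homotopy 7-sphere has a unique $\theta$-structure, of weight $\tfrac17$. The resulting oriented TQFT therefore takes the value $\tfrac17\zeta^{-1}$ on $S^7$, and the different value $\tfrac17\zeta^{-1}\zeta^{8}$ on the boundary of the $E_8$-plumbing.

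We now construct the theories in (a), and then turn to (ii)--(iv).

\section*{Chern--Simons theory}

Write $n = 2k-1$, and for a manifold $M$ of any dimension set
$$\kappa(M) := \sum_{i=0}^{n} (-1)^{n-i} \dim H^i(M;\bR).$$

\begin{theorem}\label{thm:CS}
Let $\theta$ be any tangential structure and let $(\omega,\zeta)$ be a defect. There is a TQFT $F : \Bord^\theta_{4k-1} \to \Mot_\zeta$ which sends an object $P$ to an affine space of dimension $\tfrac12 \dim H^n(P;\bR)$, placed in even or odd degree, and which sends a closed $(4k-1)$-manifold $M$ to $\zeta^{\kappa(M)} \omega(M)$.
\end{theorem}

This implies (a). Indeed $\kappa(\Sigma) = -1$ for a homotopy sphere, and $F(S^{4k-2})$ is a point, so capping off with a disc shows that $F(\Sigma \setminus \mathrm{int}(D^{4k-1})) = \omega(\Sigma) F(D^{4k-1})$.

The construction is modelled on the Weil representation. Its relation to the Maslov index is classical \cite{LV, Thomas}, as is the use of Wall's theorem to identify the anomaly of a 3-dimensional TQFT \cite{Walker, Turaev}. Grothendieck groups of varieties and of their Hodge modules have also been used to build lax monoidal TQFTs, in the study of representation varieties \cite{GLM}. What is new here is that the anomaly $\zeta$ may be arbitrary.

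We begin with the linear algebra. Let $U$ be a finite-dimensional real vector space, considered as a variety, and give $T^*U = U \oplus U^*$ its usual symplectic form. A \emph{generating family} over $U$ is a linear map $\pi : E \to U$ together with a quadratic form $q$ on $E$, and it \emph{generates} the Lagrangian
$$\Lambda = \{(\pi(e), \xi) \in T^*U \mid dq_e = \pi^*\xi\}.$$
Each Lagrangian $\Lambda$ has a unique generating family $(C,q)$ in which $\pi$ is the inclusion of a subspace: $C$ is the projection of $\Lambda$ to $U$, and $q(x) = \tfrac12\xi(x)$ for $(x,\xi) \in \Lambda$. We set
$$G_\Lambda := [C,q] \in K(U).$$

\begin{lemma}\label{lem:gauss}
The class $\bL := [\bA^1,0]$ is equal to $\gamma_+\gamma_-$. If $(E,\pi,q)$ generates $\Lambda$, and the restriction of $q$ to $\ker(\pi)$ has $a$ positive, $b$ negative, and $c$ zero eigenvalues, then
$$[E,q] = \gamma_+^{a}\, \gamma_-^{b}\, \bL^c\, G_\Lambda \in K(U).$$
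\end{lemma}

\begin{proof}
For regular functions $f$ and $g$ on a variety $T$ over $U$ we have
\begin{equation}\label{eq:delta}
[T \times \bA^1, f + tg] = \bL \cdot [g^{-1}(0), f],
\end{equation}
because over the locus $g \neq 0$ we may use $tg$ as the coordinate on $\bA^1$. In particular $\gamma_+\gamma_- = [\bA^2, xy] = \bL$.

We prove the formula by induction on the dimension of $\ker(\pi)$. If some $v \in \ker(\pi)$ has $q(v) \neq 0$, then $E = \bR v \oplus v^\perp$, so $[E,q] = \gamma_\pm [v^\perp, q]$ according to the sign of $q(v)$. Otherwise $q$ vanishes on $\ker(\pi)$. It is then affine-linear in the direction of any nonzero $v \in \ker(\pi)$, and \eqref{eq:delta} gives $[E,q] = \bL\, [v^\perp/\bR v, q]$. In either case the smaller family again generates $\Lambda$, and the form on its kernel has lost one eigenvalue of the appropriate kind.
\end{proof}

A Lagrangian relation $\Lambda$ from $T^*U$ to $T^*U'$ is identified with a Lagrangian in $T^*(U \times U')$ by negating the covector in $U^*$, so it determines a morphism $G_\Lambda : U \to U'$ in $\Mot_\zeta$. Suppose that $(E,q)$ generates $\Lambda$, and that $(E',q')$ generates a relation $\Lambda'$ from $T^*U'$ to $T^*U''$. A linear form on $E \oplus E'$ vanishes on $E \times_{U'} E'$ precisely when it is pulled back along the difference map $E \oplus E' \to U'$, and it follows that $(E \times_{U'} E', q+q')$ generates $\Lambda' \circ \Lambda$. By Lemma \ref{lem:gauss} we therefore have
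\begin{equation}\label{eq:projective}
G_{\Lambda'} \circ G_\Lambda \in \bC^\times \cdot G_{\Lambda' \circ \Lambda}.
\end{equation}
Furthermore $G_{\Lambda \oplus \Lambda'} = G_\Lambda \otimes G_{\Lambda'}$, and the identity and symmetry relations are sent to the identity and symmetry morphisms.

To remove the scalar ambiguity in \eqref{eq:projective} we use the following version of the classification of invertible TQFTs by their partition functions (cf.\ \cite{FH, Yonekura}).

\begin{lemma}\label{lem:invertible}
Let $\cat{D}$ be an essentially small rigid symmetric monoidal category in which there is a morphism $Q \to P$ whenever there is a morphism $P \to Q$. Let $\alpha : \cat{D}(\mathbf{1},\mathbf{1}) \to \bC^\times$ be a homomorphism. Suppose that for each object $P$ the function $(f,g) \mapsto \alpha(g \circ f)$ on $\cat{D}(\mathbf{1},P) \times \cat{D}(P,\mathbf{1})$ is the product of a function of $f$ and a function of $g$. Then $\alpha$ extends to a symmetric monoidal functor from $\cat{D}$ to the groupoid of complex super lines.
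\end{lemma}

\begin{proof}
Linearise $\cat{D}$ and $\alpha$ over $\bC$, and divide by the tensor ideal of those morphisms $f$ such that $\alpha(\mathrm{tr}(g \circ f))=0$ for all $g$. By duality and the assumption on $\alpha$, the morphism spaces of the quotient have dimension at most one. Each morphism of $\cat{D}$ is nonzero in the quotient, because there is a morphism in the opposite direction and $\alpha$ does not take the value zero. Both compositions of such a pair are then nonzero multiples of the identity. So every morphism of $\cat{D}$ becomes invertible, and applying this to evaluation morphisms shows that every object does too.

Thus $\cat{D}$ maps to a Picard groupoid with $\pi_1 = \bC^\times$, by a functor inducing $\alpha$. Finally, any homomorphism from $\pi_1$ of a Picard groupoid to $\bC^\times$ is induced by a symmetric monoidal functor to super lines, as the latter form the connective cover of the shifted Brown--Comenetz dual $\Sigma I\bC^\times$ of the sphere \cite[Section 5]{FH}.
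\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CS}]
As $n$ is odd, the cup product gives a symplectic form on $H^n(P;\bR)$ for each closed $2n$-manifold $P$. We are free to negate all these forms at once, and will make this choice of sign below. Replacing the bordism category by an equivalent one, we may suppose that each object comes with a \emph{polarisation}, that is, a symplectic isomorphism $H^n(P;\bR) \cong T^*U_P$. For a bordism $M : P \leadsto Q$, the image $\Lambda_M$ of
$$H^n(M;\bR) \lra H^n(P;\bR) \oplus H^n(Q;\bR)$$
is a Lagrangian relation by Poincar\'e duality, and these relations compose correctly by the Mayer--Vietoris sequence.

Let $\cat{D}$ be the category with the same objects, whose morphisms are pairs $(M,G)$ of a $\theta$-bordism and an element $G \in \bC^\times \cdot G_{\Lambda_M}$. By \eqref{eq:projective} it is a symmetric monoidal category. It is rigid, as duality data in the bordism category can be lifted and then rescaled. A bordism with a stable tangential structure can be reversed, so $\cat{D}$ satisfies the first hypothesis of Lemma \ref{lem:invertible}. Because $K_\zeta \neq 0$, an endomorphism of its unit is a pair $(M,G)$ of a closed $\theta$-manifold and a number $G \in \bC^\times$. We define
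$$\alpha(M,G) := \zeta^{\kappa(M)}\, \omega(M)\, G^{-1}.$$
Suppose that Lemma \ref{lem:invertible} applies to $\alpha$. Then $F(P) := \alpha(P) \otimes U_P$ and $F(M) := \alpha(M,G) \otimes G$ define a symmetric monoidal functor $\cat{D} \to \Mot_\zeta$. The morphism $F(M)$ is unchanged by rescaling $G$, so $F$ descends to the bordism category, and it has the required properties.

It remains to verify the second hypothesis of Lemma \ref{lem:invertible} for an object $P$. It is vacuous unless there is a $\theta$-bordism $M_0 : \emptyset \leadsto P$, so we fix one. Different polarisations of $P$ give isomorphic objects of $\cat{D}$, so writing $U = U_P$ we may suppose that $\Lambda_{M_0} = U^*$. Let $M : \emptyset \leadsto P$ and $M' : P \leadsto \emptyset$ be $\theta$-bordisms, and let $\Lambda, \Lambda' \subset T^*U$ be their Lagrangians, generated by subspaces $(C,q)$ and $(C',q')$ of $U$. We write $\sim$ for equality up to the product of a function of $M$ and a function of $M'$, and must show that
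\begin{equation}\label{eq:goal}
\zeta^{\kappa(M \cup M')}\, \omega(M \cup M') \sim G_{\Lambda'} \circ G_\Lambda = [C \cap C', q-q'].
\end{equation}

Let the form $q-q'$ on $C \cap C'$ have $a$ positive, $b$ negative, and $c$ zero eigenvalues. The right-hand side of \eqref{eq:goal} is then $\zeta$ to the power
$$2(a+c) = (a-b) + c + \dim(C \cap C').$$
The projection $\Lambda \cap \Lambda' \to U$ has image the radical of $q-q'$, and has kernel the annihilator of $C+C'$. Therefore
$$\dim(\Lambda \cap \Lambda') = c + \dim(C \cap C') + \dim U - \dim C - \dim C',$$
and so $G_{\Lambda'} \circ G_\Lambda \sim \zeta^{\dim(\Lambda \cap \Lambda')} \cdot \zeta^{a-b}$. We match these two factors with those on the left-hand side of \eqref{eq:goal}.

For the first, truncate the Mayer--Vietoris sequence of $M \cup M'$ at the surjection $H^n(M;\bR) \oplus H^n(M';\bR) \to \Lambda + \Lambda'$. Taking the alternating sum of dimensions gives
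$$\kappa(M \cup M') = \kappa(M) + \kappa(M') - \kappa(P) + \dim(\Lambda \cap \Lambda'),$$
so $\zeta^{\kappa(M \cup M')} \sim \zeta^{\dim(\Lambda \cap \Lambda')}$.

For the second, glue the cylinders on $M \cup \overline{M}_0$ and on $M_0 \cup M'$ along the copies of $M_0$ in their outgoing ends. This gives a $\theta$-bordism
$$W : (M \cup \overline{M}_0) \sqcup (M_0 \cup M') \leadsto M \cup M',$$
so $\omega(M \cup M') \sim \zeta^{\sigma(W)}$. The cylinders have signature zero. Wall's non-additivity theorem \cite{WallNA} then says that, up to a sign depending only on conventions, $\sigma(W)$ is the signature of the quadratic form $(v,v') \mapsto \langle v, v' \rangle$ given by the symplectic pairing on
$$\{(v,v') \in \Lambda \oplus \Lambda' \mid v - v' \in \Lambda_{M_0}\}.$$
As $\Lambda_{M_0} = U^*$, such a pair has the form $v = (x,\xi)$, $v' = (x,\xi')$, where $x$ is an arbitrary element of $C \cap C'$, and $\langle v,v' \rangle = \xi(x) - \xi'(x) = 2(q-q')(x)$. Thus $\sigma(W) = \pm(a-b)$ with a universal sign. Negating the symplectic forms reverses this sign, and we choose them so that it is positive. This proves \eqref{eq:goal}.
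\end{proof}

By \cite{GRW}, it follows that the category $\Mot_\zeta$ in Theorem \ref{thm:spheres} is not well-rounded if $\chi$ is nontrivial on $\mathrm{bP}_{4k}$. Nor does it admit a $\bC$-linear symmetric monoidal functor to a nonzero well-rounded category.

\section*{Other manifolds}

To treat manifolds which are not simply-connected we allow local coefficients. Let $n$ now be any positive integer, and let $\cE$ be a local system on $B$ of finite-dimensional real vector spaces, equipped with a nondegenerate $(-1)^{n+1}$-symmetric form. Then $H^n(P;\cE)$ is symplectic for each closed $2n$-dimensional $\theta$-manifold $P$, and each $(2n+2)$-dimensional $\theta$-manifold $W$ has a twisted signature $\sigma(W;\cE)$. We define $\widetilde{\Omega}^\theta$, defects, and $\kappa$ as before, with $\cE$ in place of $\bR$. The only topological inputs to the proof of Theorem \ref{thm:CS} were Poincar\'e duality, the Mayer--Vietoris sequence, and the theorems of Novikov and Wall on the signature of a union. These all hold with such coefficients \cite{Meyer}, so Theorem \ref{thm:CS} does too, in dimension $2n+1$.

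For example, let $B = \BSO \times B\bZ/2$ and $n = 2k-1$. Let $\cE$ be the sum of the sign representation, with a positive form, and the trivial representation, with a negative form. Then $\sigma(W;\cE) = \sigma(\widetilde{W}) - 2\sigma(W)$, where $\widetilde{W}$ is the double cover, and the exponential of the Browder--Livesay--Hirzebruch invariant is a defect with $\zeta = e$. Summing over double covers gives an oriented TQFT which recovers this invariant on manifolds homotopy equivalent to $\bR\bP^{4k-1}$. It therefore distinguishes infinitely many of them when $k \geq 2$ (see the introduction to \cite{CW}).

For a general statement, say that a TQFT $F$ with $\theta$-structure \emph{distinguishes} closed oriented manifolds $M$ and $N$ if the sets $\{F(M,\ell)\}$ and $\{F(N,\ell)\}$ are different, where $\ell$ ranges over all $\theta$-structures. This is the sense in which, by \cite[Theorem 3]{GRW}, no TQFT with well-rounded target distinguishes $M$ from its connected-sum with the Milnor sphere. With Theorem \ref{thm:CS} in hand, surgery theory gives the following.

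\begin{theorem}\label{thm:complete}
Let $M$ and $N$ be closed connected oriented manifolds of dimension $d \geq 5$ which are not distinguished by any motivic TQFT.
\begin{enumerate}
\item If $N$ is simply-connected and $d \not\equiv 1 \bmod 4$, then $M$ is oriented diffeomorphic to $N$.
\item If $N$ is simply-connected and $d \equiv 1 \bmod 4$, then $M$ is oriented diffeomorphic to $N$ or to its connected-sum with the Kervaire sphere.
\item If $\pi_1(N)$ is finite, then $M$ lies in one of finitely many $h$-cobordism classes determined by $N$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $\pi := \pi_1(N)$ is finite, and let $\theta : N \to \BSO$ classify the stable tangent bundle of $N$. The groups $\Omega_*^\theta$ are finitely-generated, and $\Omega^\theta_{d+1}$ is finite because $H_{d+1}(N;\bQ) = 0$.

We make a finite list of TQFTs with $\theta$-structure. First choose finitely many characters separating the elements of $\Omega_d^\theta$. By Lemma \ref{lem:invertible} each of these extends to a TQFT valued in super lines, and hence in $\Mot_1$. If $d = 2n+1$ we add some more. Each irreducible unitary representation of $\pi$ gives a local system $\cE$, using the real or the imaginary part of its Hermitian form according as $n$ is odd or even. For each such $\cE$ the group $\widetilde{\Omega}^\theta$ is finitely-generated. We choose finitely many defects separating its elements, and add the associated Chern--Simons theories to the list. The list forms a single motivic TQFT $F$, because $\prod_j \Mot_{\zeta_j} \simeq \Mot_R$ for $R = \prod_j K_{\zeta_j}$.

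By assumption there is a $\theta$-structure $\ell$ on $M$ such that $F(M,\ell) = F(N,\mathrm{Id})$. The first part of the list shows that there is a $\theta$-bordism $W$ from $(M,\ell)$ to $(N,\mathrm{Id})$. In particular $\ell : M \to N$ has degree one. This step did not use the finiteness of $\pi$, so exchanging the roles of $M$ and $N$ also gives a degree one map $N \to M$. Degree one maps are surjective on fundamental groups, so both maps induce isomorphisms on them, and lift to degree one maps between the compact universal covers. These lifts are surjective on homology, and hence bijective, as finitely-generated abelian groups are Hopfian. Thus $\ell$ is a homotopy equivalence.

It follows that $\kappa(M) = \kappa(N)$ for each $\cE$. The rest of the list then shows that $(M,\ell)$ and $(N,\mathrm{Id})$ are equal in each of the groups $\widetilde{\Omega}^\theta$, so for each $\cE$ they are joined by a $\theta$-bordism whose twisted signature vanishes. Closed $(d+1)$-dimensional $\theta$-manifolds have vanishing twisted signatures, as $\Omega^\theta_{d+1}$ is finite. Hence $\sigma(W;\cE) = 0$ for every $\cE$.

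Now $W \to N \times [0,1]$ is a degree one normal map which is a homotopy equivalence on the boundary. It has a surgery obstruction $x \in L^h_{d+1}(\bZ[\pi])$, and $M$ is $h$-cobordant to the result of acting on $N$ by $x$ \cite[Chapter 10]{WallSCM}. The twisted signatures of $N \times [0,1]$ vanish, so for odd $d$ we have shown that $x$ has trivial multisignature. If $\pi$ is trivial, then $L_{d+1}(\bZ)$ is zero for $d$ even, is detected by the signature for $d \equiv 3 \bmod 4$, and is $\bZ/2$, acting by the Kervaire sphere, for $d \equiv 1 \bmod 4$. The $h$-cobordism theorem gives (1) and (2). For any finite $\pi$ the odd $L$-groups are finite and the multisignature has finite kernel on the even ones \cite[Chapter 13A]{WallSCM}, \cite{WallVI}, which gives (3).
\end{proof}

\section*{State spaces}

A $(4k-1)$-manifold may also be presented to a $4k$-dimensional TQFT $F$, which returns a vector space. Over a field of characteristic zero this does not help to detect $\Sigma \in \mathrm{bP}_{4k}$. Indeed $\dim F(\Sigma) = F(\Sigma \times S^1)$, and \cite[Theorem 1]{GRW} applies to the TQFT $F(- \times S^1)$. In characteristic $p$ this argument only determines the dimension modulo $p$, and for super vector spaces it only determines the superdimension. In both cases the conclusion fails.

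\begin{theorem}\label{thm:states}
Let $k \geq 2$ and let $\Bbbk$ be a field of characteristic $p>0$. There is an oriented TQFT $F : \Bord^{SO}_{4k} \to \cat{Vect}_\Bbbk$ such that $F(S^{4k-1}) \neq 0$, but $F(\Sigma) = 0$ for every exotic $(4k-1)$-sphere $\Sigma$. The same holds in characteristic zero if the target is replaced by super vector spaces.
\end{theorem}

\begin{proof}
We modify the universal construction of \cite{BHMV}. Let $r$ be as in statement (b) in the proof of Theorem \ref{thm:spheres}. For a closed connected $4k$-manifold $X$, set $e(X) = 1$ if $X$ has the $\bZ/r$-cohomology of a sphere, and $e(X)=0$ otherwise. For a closed connected $(4k-1)$-manifold $M$, let $V(M)$ be the vector space spanned by the connected manifolds $W$ with boundary $M$, modulo the radical of the pairing $e(W \cup_M W')$ with the connected manifolds $W'$ having boundary $\overline{M}$.

By the Mayer--Vietoris sequence and Poincar\'e duality, $e(W \cup_M W') = 1$ if and only if
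$$H^i(W;\bZ/r) \oplus H^i(W';\bZ/r) \lra H^i(M;\bZ/r)$$
is bijective for $0 < i < 4k-1$. This depends on $W$ only through whether its restriction maps are injective and what their images are. There are finitely many possibilities, so $V(M)$ is finite-dimensional, with dual $V(\overline{M})$.

A connected $4k$-manifold $W$ with boundary components $M_1, \ldots, M_j$ defines a multilinear form on the spaces $V(\overline{M}_i)$, by filling in every component and applying $e$. We regard this as a vector $v_W \in \bigotimes_i V(M_i)$. Cylinders give the identity maps. If two distinct connected manifolds are glued along a single boundary component, then the vector of the union is the contraction of their vectors, as one sees by filling in all the other components. On the other hand, if two boundary components of a single connected manifold are glued together, then the result contains a nonseparating hypersurface, and so its vector is zero. This need not agree with the contraction, and we correct it as follows.

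Let $A = \Bbbk[x]/(x^p)$, with a Frobenius form $\epsilon$, and let $a_j \in A^{\otimes j}$ be dual to the form $(x_1, \ldots, x_j) \mapsto \epsilon(x_1 \cdots x_j)$. Contracting one factor of $a_i$ with one factor of $a_j$ gives $a_{i+j-2}$. Contracting two factors of $a_j$ with each other gives the form $\mathrm{tr}_A(x_1 \cdots x_{j-2})$, which is zero because $A$ is local of dimension $p$. For connected $M$ and $W$ we now set
$$F(M) := V(M) \otimes A, \qquad F(W) := v_W \otimes a_j,$$
and we extend to disjoint unions by tensor product. Both kinds of gluing then correspond to contraction, so $F$ is a TQFT. For super vector spaces we instead take $A$ to be the exterior algebra on two odd generators, on which every multiplication operator has supertrace zero.

We have $F(S^{4k-1}) \neq 0$ since $e(S^{4k})=1$. If $\Sigma$ is a homotopy sphere with $F(\Sigma) \neq 0$, then it bounds a $\bZ/r$-acyclic manifold $W$. The reduced integral homology of $W$ is finite of order prime to $r$, so $\sigma(W)=0$ and $[W,\BSO]$ is a finite group of order prime to $r$. In particular the stable tangent bundle of $W$ is divisible by $r$, and $\Sigma$ is standard by (b).
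\end{proof}

\appendix
\section*{Appendix: Motivic Gaussian integrals over the reals}

Here we prove that the rings $K_\zeta$ are nonzero. The ground field matters: over a field of characteristic $\neq 2$ in which $-1$ is a sum of two squares, such as $\bC$ or a finite field, the forms $\pm(x^2+y^2)$ are isometric, and the analogous ring vanishes unless $\zeta^4=1$.

\begin{theorem}\label{thm:nonzero}
There is an additive homomorphism $\beta : K \to \bZ[u]$ such that
$$\beta(1) = 1, \qquad \beta(\gamma_+ z) = u \cdot \beta(z), \qquad \beta(\gamma_- z) = \beta(z)$$
for all $z \in K$. Consequently $K_\zeta \neq 0$ for every $\zeta \in \bC^\times$.
\end{theorem}

The last statement follows from the first, as setting $u = \zeta^2$ gives a linear form on $K_\zeta$ which sends 1 to 1.

The homomorphism $\beta$ extends the virtual Poincar\'e polynomial of McCrory and Parusi\'nski \cite{MP} to varieties with exponentials, and we construct it by their method. That virtual Poincar\'e polynomials can recover the index of a real quadratic form was observed by Fichou \cite{Fichou}. We need the stronger statement above, about multiplication of an arbitrary class by $\gamma_\pm$.

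We will use two results on varieties in characteristic zero. The first is Bittner's presentation \cite[Theorem 5.1]{Bittner}: the Grothendieck group of varieties over a base $S$ is generated by the smooth varieties $X$ which are proper over $S$, subject only to $[\emptyset]=0$ and to $[\widetilde{X}] - [E] = [X] - [Y]$, where $\widetilde{X}$ is the blow-up of $X$ along a smooth closed subvariety $Y$ and $E$ is the exceptional divisor. The second is that there is a resolution of singularities which is an isomorphism over the smooth locus and commutes with smooth morphisms \cite[Theorem 3.36]{Kollar}.

\subsection*{The homomorphism}

For a variety $X$ with a regular function $f$, set
$$X_t := \{x \in X(\bR) \mid f(x) \geq -t\}, \qquad h^*(X,f) := H^*_c(X_t;\bF_2) \quad \text{for } t \gg 0.$$
By semialgebraic triviality these groups are finite-dimensional, and are independent of $t$ once it is large. A closed subvariety gives a long exact sequence. A closed half-line has no compactly-supported cohomology, so $h^*$ vanishes on any projection $T \times \bA^1 \to \bA^1$.

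\begin{lemma}\label{lem:beta}
There is an additive homomorphism $\beta : K \to \bZ[u]$ such that
$$\beta[X,f] = \sum_i \dim h^i(X,f) \cdot u^i$$
whenever $X$ is smooth and $f : X \to \bA^1$ is proper. It satisfies $\beta(1) = 1$ and $\beta(\bL z) = u \cdot \beta(z)$.
\end{lemma}

\begin{proof}
We verify Bittner's relations over $S = \bA^1$. The formula is additive under disjoint union, so we may suppose that $X$ is irreducible and $Y \neq X$. For large $t$ the number $-t$ is a regular value of $f$ on both $X$ and $\widetilde{X}$. Then $\widetilde{X}_t \to X_t$ is a proper map of possibly noncompact manifolds with boundary, and is a diffeomorphism over a dense open subset. It has degree one modulo 2, so by Poincar\'e duality it is injective on $H^*_c(-;\bF_2)$. As $\widetilde{X} \setminus E = X \setminus Y$ there is a long exact sequence
$$\cdots \lra h^i(X,f) \lra h^i(\widetilde{X},f) \oplus h^i(Y,f) \lra h^i(E,f) \lra \cdots,$$
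and by injectivity it breaks into short exact sequences. This gives the blow-up relation.

The group $K$ is the quotient of the Grothendieck group of varieties over $\bA^1$ by the classes of the projections $T \times \bA^1 \to \bA^1$. By resolution of singularities it suffices to take $T$ smooth and complete, and then $\beta$ vanishes on these classes because $h^*$ does. So $\beta$ is defined on $K$, and clearly $\beta(1)=1$. Finally $(1+\bL)[X,f] = [X \times \bP^1, f]$ and $\bP^1(\bR)$ is a circle, so the last formula follows from the K\"unneth theorem.
\end{proof}

\subsection*{Multiplication by a Gaussian}

The product $\gamma_- [X,f]$ is represented by the function $f(x) - y^2$ on $X \times \bA^1$. This need not be proper, so to calculate $\beta$ we must compactify it.

\begin{lemma}\label{lem:compactify}
Let $X$ be smooth and $f : X \to \bA^1$ be proper, and consider the function $s = f(x) - y^2$ on $Z := X \times \bA^1$. There is a smooth variety $\overline{Z}$, containing $Z$ as an open subvariety, and a proper extension $s : \overline{Z} \to \bA^1$, such that $\overline{Z} \setminus Z$ is isomorphic over $\bA^1$ to a product $D \times \bA^1$.
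\end{lemma}

\begin{proof}
Choose a complete variety $\overline{X}$, containing $X$ as a dense open subvariety, to which $f$ extends as a morphism $\overline{f} : \overline{X} \to \bP^1$. As $f$ is proper we have $\overline{f}^{-1}(\bA^1) = X$. The variety
$$Z_0 := \{(x,y,s) \in \overline{X} \times \bP^1 \times \bA^1 \mid \overline{f}(x) = y^2 + s\}$$
is proper over $\bA^1$, and its open subvariety $y \neq \infty$ is $Z$, which is smooth. Let $\overline{Z}$ be the functorial resolution of $Z_0$. We will compare it with the resolution of
$$Z_1 := \{(x,y') \in \overline{X} \times \bP^1 \mid \overline{f}(x) = (y')^2\}.$$

Consider the surface
$$O := \{(w,s,v) \in \bA^3 \mid v^2 = 1 + sw^2,\ v \neq 0,\ v \neq -1\}.$$
It has two maps to $\bP^1 \times \bA^1$, given by $(y,s) = (1/w, s)$ and by $(y',s) = (v/w, s)$. Both are \'etale, and for both the preimage of $\{\infty\} \times \bA^1$ is the line $w=0$, $v=1$, which is mapped isomorphically. As $(y')^2 = y^2+s$, the pullback of $Z_0$ along the first map is isomorphic over $O$ to the pullback of $Z_1 \times \bA^1$ along the second. Resolution commutes with smooth morphisms, so the same is true after resolving $Z_0$ and $Z_1$. Restricting to the line $w=0$ gives $\overline{Z} \setminus Z \cong D \times \bA^1$, where $D$ is the fibre over $y' = \infty$ of the resolution of $Z_1$.
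\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonzero}]
Let $X$ be smooth and $f$ be proper, and let $Z \subset \overline{Z}$ be as in Lemma \ref{lem:compactify}. The complement $D \times \bA^1$ is zero in $K$ and has vanishing $h^*$, so
$$\gamma_- [X,f] = [Z,s] = [\overline{Z},s] \qquad \text{and} \qquad h^*(\overline{Z},s) \cong h^*(Z,s).$$
Now $Z_t = \{(x,y) \mid y^2 \leq f(x) + t\}$, and its projection to $X_t$ is a proper surjection whose fibres are closed intervals or points. Hence $h^*(Z,s) \cong h^*(X,f)$. Applying Lemma \ref{lem:beta} to $\overline{Z}$ and to $X$ gives $\beta(\gamma_-[X,f]) = \beta[X,f]$.

Such classes generate $K$, so $\beta(\gamma_- z) = \beta(z)$ for all $z$. Using Lemma \ref{lem:gauss} we conclude that
\[\beta(\gamma_+ z) = \beta(\gamma_-\gamma_+ z) = \beta(\bL z) = u \cdot \beta(z). \qedhere\]
\end{proof}

\end{document}
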